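# Global existence and asymptotic stability for an undamped hyperelastic body in a viscous fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a three-dimensional nonlinearly elastic body moving freely in an incompressible Navier–Stokes fluid, with no dissipation in the body or on the interface. We prove that small smooth data give global smooth solutions, which converge to a rigid placement of the body faster than any power of time. For incompressible materials, such as the neo-Hookean one, this holds for every smooth shape. For compressible isotropic materials, such as the St. Venant–Kirchhoff one, it holds for generic shapes. Among convex compressible bodies of positive curvature, it covers exactly those for which the linearized problem has no undamped pressure wave.

## 1. Introduction

### 1.1 The problem

Let $\Omega_s\Subset\Omega\subset\mathbb R^3$ be bounded smooth domains such that $\Omega_f=\Omega\setminus\overline{\Omega_s}$ is connected. Let $\Gamma=\partial\Omega_s$, with outer normal $n$. We write $1_f,1_s$ for the indicator functions of the phases. The density $\rho$ is a positive constant in each phase, and $\nu>0$ is the fluid viscosity.

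The stored energy $W$ is smooth near $SO(3)$ and satisfies
$$W(RF)=W(F)\quad(R\in SO(3)),\qquad W(I)=0,\qquad DW(I)=0 .$$
We assume that $\mathbb C_0=D^2W(I)$ is positive definite on symmetric matrices. There are two cases, according to the region $\Omega_*$ on which incompressibility is imposed.

* **(I) Incompressible solid:** $\Omega_*=\Omega$ and $Q=\{q\in L^2(\Omega):\int_{\Omega_f}q=0\}$.
* **(C) Compressible solid:** $\Omega_*=\Omega_f$ and $Q=\{q\in L^2(\Omega):q=0\text{ in }\Omega_s\}$.

The unknowns are the motion $\eta$, with $\eta(t)-\mathrm{id}\in H^1_0(\Omega)$, and the pressure $q(t)\in Q$. Put
$$A=1_{\Omega_*}\operatorname{cof}\nabla\eta,\qquad \mathbb B(F)G=\nu(GF^{-1}+F^{-T}G^T)F^{-T}.$$
The equations in Lagrangian coordinates are
$$
\begin{aligned}
&\rho\eta_{tt}=\operatorname{div}\big(1_f\mathbb B(\nabla\eta)\nabla\eta_t+1_sDW(\nabla\eta)-qA\big)+f\quad\text{in }\mathcal D'(\Omega),\\
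&\det\nabla\eta=1\ \text{ in }\Omega_*,\qquad (\eta,\eta_t)(0)=(\eta_0,v_0).
\end{aligned}\tag{1.1}
$$
They comprise the Navier–Stokes equations in $\eta(t,\Omega_f)$, elastodynamics in $\Omega_s$, continuity of velocity and traction across the moving interface, and no slip on $\partial\Omega$. In both cases the body keeps its natural total volume.

The choice $W=\frac\mu2(|F|^2-3)-\mu\log\det F$ in case (I) gives the neo-Hookean stress $-qI+\mu(FF^T-I)$ used by Abels and Liu [1]. Case (C) includes the St. Venant–Kirchhoff law of Coutand and Shkoller [6].

"Smooth" always means $C^\infty$ up to the boundary in each phase. We write $\|\cdot\|_{k,f}$ and $\|\cdot\|_{k,s}$ for the $H^k$ norms in the phases, and $\|\cdot\|_k$ for their sum. We also set
$$|z|_k=\sum_{j\le k}\|\partial_t^jz\|_{k-j},\qquad \langle t\rangle=1+t .$$

Smooth data $(\eta_0,v_0,f)$ are *compatible* if some smooth pair $(\eta^a,q^a)$, with values in $(\mathrm{id}+H^1_0)\times Q$, satisfies (1.1) to infinite order at $t=0$. These are the usual conditions, necessary for a smooth solution. For example, the rest state is compatible with every force that vanishes near $t=0$.

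### 1.2 Previous results

Local existence is due to Coutand and Shkoller, for linear [5] and quasilinear [6] elasticity. Abels and Liu [1] proved local existence for a growing neo-Hookean solid, after adding a Kelvin–Voigt viscosity that makes the solid parabolic.

Most global results assume extra dissipation.

* Ignatova, Kukavica, Lasiecka and Tuffaha [14], and Kukavica and Ożański [16], treat damped linear wave equations.
* Qin and Yao [18] treat a nonlinear structure with dissipation on the interface.
* Ingimarson, Kukavica and Ożański [15] obtain global a priori estimates for a damped wave equation and a curved interface by placing a vacuum bubble in the fluid. They describe their problem in a general domain without the bubble as open.

Without damping, the best result I know is that of Coutand [4]. It gives global existence when the solid obeys the *linear wave equation* and the interface is close to a *flat* periodic one.

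When the interface is held fixed and the elasticity is linear, the long-time behaviour was determined by Avalos and Triggiani [2], Disser and Luckas [9], and Disser [8]. The obstruction to decay is a *pressure wave*: a periodic oscillation of the solid that leaves the fluid at rest.

### 1.3 Results

Let $\widehat{1_s}$ be the Fourier transform of $1_s$. In case (C) we use the condition
$$\int_{\mathbb S^2}|\widehat{1_s}(k\theta)|^2\,d\theta\ge c\,(1+k)^{-4}\quad\text{for some }c>0\text{ and all }k\ge0.\tag{P}$$

**Theorem 1.** *Assume either case (I), with no condition on the shape, or case (C) with $\mathbb C_0$ isotropic and (P). There are an integer $s_0$ and $\varepsilon_0>0$ with the following property. Let $(\eta_0,v_0,f)$ be smooth compatible data, with $f=0$ for $t\ge1$ and*
$$\varepsilon:=\|\eta_0-\mathrm{id}\|_{s_0}+\|v_0\|_{s_0}+\|f\|_{C^{s_0}}\le\varepsilon_0 .$$
*Then (1.1) has a unique smooth solution on $[0,\infty)$, and*
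$$\sup_{t\geq 0}\big(\|\eta-\mathrm{id}\|_4+\|\eta_t\|_4+\|q\|_3\big)\le C\varepsilon .$$
*In particular, each $\eta(t)$ is a bi-Lipschitz homeomorphism of $\overline\Omega$, so no contact occurs. There is a smooth map $\eta_\infty$, equal to a rigid motion on $\Omega_s$, such that for all $m$ and $p$,*
$$|\eta-\eta_\infty|_m+|q|_m=O(t^{-p})\qquad(t\to\infty).$$

To my knowledge, this is the first global existence theorem for smooth solutions of the undamped free-boundary problem with either a curved reference interface or a nonlinear elastic law.

Call $\Omega_s$ a *Schiffer domain* if $\widehat{1_s}$ vanishes on some sphere $\{|\xi|=k\}$. These are the domains that carry pressure waves, and their boundaries are real analytic [8, 20]. Balls are examples, and other convex examples are constructed in [12]. Condition (P) excludes Schiffer domains, and it excludes little else.

**Proposition 2.** *Suppose that $\Omega_s$ is not a Schiffer domain. Then (P) holds in each of the following cases:*

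*(a) $\Gamma$ has a point of nonzero Gauss curvature whose normal line is normal to $\Gamma$ at no other point;*

*(b) $\Omega_s$ is convex with positive Gauss curvature.*

*In particular, (P) holds for a residual set of shapes in the $C^\infty$ topology, and for every ellipsoid other than a ball.*

Some condition is needed in case (C), since the conclusion of Theorem 1 fails for an isotropic ball (Section 8). We do not optimize $s_0$. We treat the mechanical problem for an immersed body; the growth law and the dry outer wall of [1] are not covered.

### 1.4 Method

Fluid viscosity damps elastic waves only with a loss of derivatives, as is known for linear heat–wave systems [21]. We show that this weak damping suffices, by proving two statements.

1. If low norms decay like $t^{-10}$, then norms of order $m$ grow at most like $t^9$, with an exponent *independent of $m$* (Sections 3 and 4).
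2. Under such a bound, the basic energy decays at a rate that tends to infinity with $m$ (Sections 6 and 7).

Combining growth of high norms with decay of low norms is an idea of Toscani–Villani [19] and Guo–Tice [13]. We differentiate the energy identity only in time, as in [7]. We recover spatial regularity by viewing the interface conditions as an ordinary differential equation in time, a device related to [6]. The observability argument uses Lions's multiplier for wave equations with a pressure [17], and the Burq–Zworski passage from resolvent estimates to observability [3].

## 2. Preliminaries

Besides the Korn, Sobolev and interpolation inequalities, we use two standard results on a bounded smooth domain $D$.

* **Bogovskii's operator** [10, Thm. 10.11]. There is a bounded linear right inverse $\mathcal B$ of the divergence, from mean-zero $L^2(D)$ to $H_0^1(D)$. It satisfies $\|\mathcal B\operatorname{div}h\|_{L^2}\lesssim\|h\|_{L^2}$ for $h\in H^1(D)$ with zero normal trace.
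* **Geometric rigidity** [11]. For $y\in H^1(D)$ there is $R\in SO(3)$ with $\|\nabla y-R\|_{L^2}\lesssim\|\operatorname{dist}(\nabla y,SO(3))\|_{L^2}$.

Put $\|\phi\|_*=\|\phi\|_0+\|\phi\|_{1,f}$. Integrating by parts in $\Omega_s$, and taking the trace of $\phi$ from $\Omega_f$, gives
$$\Big|\int_\Omega G:\nabla\phi\Big|\lesssim(\|G\|_{0,f}+\|G\|_{1,s})\|\phi\|_*\qquad(\phi\in H^1_0(\Omega)).\tag{2.1}$$

**Linearization.** A smooth pair $(\eta,q)$ with values in $(\mathrm{id}+H_0^1)\times Q$ is *admissible* if
$$\|\eta-\mathrm{id}\|_4+\|\eta_t\|_4+\|q\|_3<\delta .$$
Here $\delta$ is a small constant that depends only on the domains and the materials. The linearization of the momentum equation at such a pair is
$$\mathcal L(w,\pi)=\rho w_{tt}-\operatorname{div}(\mathbb A\nabla U-\pi A+\mathbb D\nabla w),\qquad U=1_sw+1_fw_t,$$
where $\nabla U$ is taken in each phase and
$$
\begin{aligned}
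\mathbb A&=1_f\mathbb B(\nabla\eta)+1_s\big(D^2W(\nabla\eta)-qD^2\!\det(\nabla\eta)\big),\\
\mathbb DG&=1_f\big((D\mathbb B(\nabla\eta)G)\nabla\eta_t-qD^2\!\det(\nabla\eta)G\big).
\end{aligned}
$$
A solution of (1.1) satisfies $\mathcal L(\eta_t,q_t)=f_t$ and $A:\nabla\eta_t=0$.

In each phase the coefficients are smooth functions of
$$\xi=(\nabla\eta-I,\ q,\ 1_f\nabla\eta_t),$$
and they lie within $O(\delta)$ of their rest values in $C^1$. The tensor $\mathbb A$ is symmetric in $\Omega_s$. Korn's inequality and duality with $\mathcal B$ give, for $z\in H^1_0(\Omega)$ and $\pi\in Q$,
$$\int_{\Omega_f}\mathbb A\nabla z:\nabla z\ge c\|z\|_{1,f}^2,\qquad \int_{\Omega_s}\mathbb A\nabla z:\nabla z\ge c\|z\|_{1,s}^2-C\|z\|_0^2,\tag{2.2}$$
$$\|\pi\|_0\lesssim\|\operatorname{div}(\pi A)\|_{H^{-1}(\Omega)}.\tag{2.3}$$
The vector $(\operatorname{cof}\nabla\eta)n$ involves only tangential derivatives, so it is continuous across $\Gamma$. Hence $\operatorname{div}\operatorname{cof}\nabla\eta=0$ in $\mathcal D'(\Omega)$.

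**Tangential derivatives.** Choose $d\in C^\infty(\overline\Omega)$ that vanishes exactly on $\Gamma\cup\partial\Omega$, with $\nabla d\ne0$ there. Let $V$ range over the fields $\operatorname{curl}(de_i)$ and $\operatorname{curl}(dx_je_i)$. They are divergence free and tangent to both boundaries. Their smooth combinations include $\nabla d\times e_i$ and $de_i$, so they control all tangential and interior derivatives. Their flows preserve volume and both phases. In $\mathcal D'(\Omega)$,
$$V\operatorname{div}P=\operatorname{div}\big(VP-P(\nabla V)^T\big),\qquad Vh=\operatorname{div}(h\otimes V).\tag{2.4}$$

**Normal derivatives.** In boundary coordinates $(y',y_3)$ put $\mathsf n=\nabla y_3$. The coefficient of $(\partial_3^2U,\partial_3\pi)$ in the pair $\big(\operatorname{div}(\mathbb A\nabla U-\pi A),\ \partial_3(A:\nabla U)\big)$ is
$$\begin{pmatrix}(\mathbb A_{ijkl}\mathsf n_j\mathsf n_l)&-A\mathsf n\\ (A\mathsf n)^T&0\end{pmatrix}.\tag{2.5}$$
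This matrix is uniformly invertible, because its upper left block is positive definite and $A\mathsf n\neq0$. In a compressible solid only that block occurs.

## 3. Spatial regularity, uniformly in time

Using spatial derivatives only, define
$$\mathcal R_k(U,\pi)=\sum_{|\beta|\ge1,\ |\beta|+|\gamma|\le k}\big\|\,|\partial^\beta(\mathbb A,A)|\,|\partial^\gamma(\nabla U,\pi)|\,\big\|_0 .$$

**Lemma 3.** *Let $(\eta,q)$ be admissible. Let $U$ and $\pi\in Q$ be smooth and satisfy*
$$\operatorname{div}(\mathbb A\nabla U-\pi A+G)=h\ \text{ in }\mathcal D'(\Omega),\qquad A:\nabla U=g,$$
*with smooth $G,h,g$. Suppose that $U=0$ on $\partial\Omega$ and that the traces on $\Gamma$ satisfy $\partial_tU^s=U^f$. Then for $k\ge1$,*
$$
\begin{aligned}
\sup_{[0,t]}(\|U\|_{k+1}+\|\pi\|_k)\le C_k\|U(0)\|_{k+1}+C_k\sup_{[0,t]}\big(&\|h\|_{k-1}+\|G\|_k+\|g\|_k\\&+\mathcal R_k(U,\pi)+\|U\|_k+\|\pi\|_{k-1}\big),
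\end{aligned}\tag{3.1}
$$
*with $C_k$ independent of $t$.*

*Proof.* **Step 1: lowest order.** Suppose that $h=0$ and that $\pi$ has mean zero in each phase. We claim that
$$\sup_{[0,t]}(\|U\|_1+\|\pi\|_0)\lesssim\|U(0)\|_1+\sup_{[0,t]}b,\qquad b=\|G\|_0+\|g\|_0+\|U\|_0.\tag{3.2}$$
It suffices to prove this for the rest coefficients, since the $O(\delta)$ differences can be put into $G$ and $g$ and then absorbed.

Let $\mathcal H$ consist of the fields in $H^1_0(\Omega)$ whose divergence is constant in each phase contained in $\Omega_*$. By Bogovskii's operator, the trace map from $\mathcal H$ to $H^{1/2}(\Gamma)$ is onto. The forms
$$a_i(u,\phi)=\int_{\Omega_i}(\mathbb A\nabla u:\nabla\phi+u\cdot\phi),\qquad i=f,s,$$
are symmetric and coercive on $H^1(\Omega_i)$. Let $E\zeta\in\mathcal H$ be the extension of $\zeta$ that minimizes $a_f+a_s$. Then $a_i(E\zeta,E\zeta)\simeq\|\zeta\|^2$, where $\|\zeta\|$ is the $H^{1/2}(\Gamma)$ norm. Moreover, $E\zeta$ is $a_i$-orthogonal to the elements of $\mathcal H$ with zero trace.

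The pressure drops out when we test with $\phi\in\mathcal H$, so
$$(a_f+a_s)(U,\phi)=O(b)\|\phi\|_1 .$$
Subtracting Bogovskii fields of size $O(b)$, we may assume that $\operatorname{div}U$ is constant in each constrained phase. This does not change the traces.

Put $\zeta=U^s|_\Gamma$. The field equal to $U-E\zeta$ in $\Omega_s$ and to $U-E\zeta_t$ in $\Omega_f$ lies in $\mathcal H$ and has zero trace. Testing with it shows that it is $O(b)$ in $H^1$. Therefore
$$a_f(E\zeta_t,E\psi)+a_s(E\zeta,E\psi)=O(b)\|\psi\|\qquad(\psi\in H^{1/2}(\Gamma)).$$
The choices $\psi=\zeta$ and $\psi=\zeta_t$ give $\|\zeta\|\lesssim\|\zeta_t\|+b$ and $\|\zeta_t\|\lesssim\|\zeta\|+b$. For $y=a_s(E\zeta,E\zeta)$, the second choice also gives $y'+c\|\zeta_t\|^2\lesssim b^2$. Hence $y'+cy\lesssim b^2$. This bounds $U$, and (2.3) bounds $\pi$, which proves (3.2).

**Step 2: tangential derivatives.** Apply $V^\alpha$ with $1\le|\alpha|\le k$. The boundary and interface conditions are preserved, and $V^\alpha\pi$ has mean zero in each phase. By (2.4), the pair $(V^\alpha U,V^\alpha\pi)$ solves a system as in Step 1, whose quantity $b$ is bounded by the right side of (3.1). So (3.2) bounds $\|V^\alpha U\|_1+\|V^\alpha\pi\|_0$.

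**Step 3: normal derivatives.** Apply $\partial_{y'}^\alpha\partial_3^l$, with $|\alpha|+l=k-1$, to the momentum equation and to the normal derivative of the constraint. By (2.5) we can solve for $\partial_{y'}^\alpha\partial_3^{l+2}U$ and $\partial_{y'}^\alpha\partial_3^{l+1}\pi$. Every other term either has fewer normal derivatives or is bounded by the right side of (3.1). Induction on $l$ finishes the proof. ∎

The required smallness of $\delta$ does not depend on $k$.

## 4. Growth of high norms

For smooth $(w,\pi)$ with values in $H^1_0\times Q$, and $U=1_sw+1_fw_t$, put
$$[w,\pi]_m(t)=\sup_{[0,t]}\Big(|w|_{m+1}+\sum_{j<m}\big(\|\partial_t^jU\|_{m+1-j}+\|\partial_t^j\pi\|_{m-j}\big)\Big)+\Big(\int_0^t\|\partial_t^{m+1}w\|_*^2\Big)^{1/2}.$$

**Proposition 4.** *Let $m\ge16$ and $\ell=\ell_m=\lfloor m/2\rfloor+6$. Let $(\eta,q)$ be admissible on $[0,T]$, and let $(w,\pi)$ be a smooth solution of $\mathcal L(w,\pi)=f_t$, $A:\nabla w=0$, where $f=0$ for $t\geq1$. Suppose that $\|\eta(0)-\mathrm{id}\|_\ell\le\Lambda$ and*
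$$|\eta_t|_\ell+|q|_\ell+|w|_\ell+|\pi|_\ell+\|\operatorname{dist}(\nabla\eta,SO(3))\|_{L^\infty(\Omega_s)}\le\Lambda\langle t\rangle^{-10}.\tag{4.1}$$
*Set $X=[w,\pi]_m$, $Y=[\eta_t,q_t]_m$, $Z=X+Y$, and*
$$K_0=Z(0)+\|\eta(0)-\mathrm{id}\|_{m+1}+\|q(0)\|_m+\|f\|_{C^{m+1}},\qquad K(t)=K_0+\Big(\int_0^t\langle s\rangle^{-18}Z^2ds\Big)^{1/2}.$$
*Then, with $C=C(m,\Lambda)$ independent of $T$,*
$$X\le\tfrac13Y+C\langle t\rangle^8K.\tag{4.2}$$

*Proof.* Put $\lambda=\langle t\rangle^{-10}$. The functions $Z$ and $K$ are nondecreasing, and
$$\lambda(t)\int_0^tZ\le\int_0^t\lambda Z\lesssim K,\qquad\Big(\int_0^t\lambda^2Z^2\Big)^{1/2}\le K.\tag{4.3}$$

**Step 1: commutators.** Let $\Xi=(\nabla w,\pi,1_f\nabla w_t)$. Let $\mathcal A$ be the set of space-time derivatives of order at most $m$ that contain at most $m-1$ time derivatives. By definition,
$$\|\partial\Xi\|_0+\|\partial\xi_t\|_0\lesssim Z\quad(\partial\in\mathcal A),\qquad |w|_{m+1}+|\eta_t|_{m+1}\le Z.\tag{4.4}$$
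Integration in time and (4.3) give
$$
\begin{gathered}
\lambda(\|\partial\xi\|_0+\|\partial\nabla w\|_{0,f})\lesssim K\quad(\partial\in\mathcal A),\qquad \lambda\|\partial\Xi\|_0\lesssim K\quad(\partial_t\partial\in\mathcal A),\\
\lambda(|w|_m+|\eta_t|_m)\lesssim K.
\end{gathered}\tag{4.5}
$$

Every product below consists of a bounded function of $\xi$, some derivatives of $\xi$, and one derivative of $\Xi$. Its total order is at most $m+2$. We put a factor of highest order in $L^2$. The other factors have order at most $\lfloor m/2\rfloor+1$, so (4.1) bounds them in $W^{1,\infty}$ in each phase. They are $O(\lambda)$ if they are derivatives of $\Xi$, $\xi_t$, $q$ or $\nabla\eta_t$, including derivatives of order zero.

Applying $\partial_t^j$ to the system gives
$$\rho\,\partial_t^{j+2}w-\operatorname{div}\big(\mathbb A\nabla\partial_t^jU-\partial_t^j\pi\,A+G_j\big)=\partial_t^{j+1}f,\qquad A:\nabla\partial_t^jU=g_j,\tag{4.6}$$
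where
$$G_j=[\partial_t^j,\mathbb A]\nabla U-[\partial_t^j,A]\pi+\partial_t^j(\mathbb D\nabla w),\qquad g_j=-[\partial_t^j,A]:\nabla U-1_f\partial_t^j(A_t:\nabla w).$$
We claim that
$$\|G_j\|_{0,f}+\|G_j\|_{1,s}\lesssim\lambda Z\qquad(j\le m),\tag{4.7}$$
and that, for $j<m$ and $k=m-j$,
$$\|G_j\|_k+\|g_j\|_k\lesssim K,\qquad \mathcal R_k(\partial_t^jU,\partial_t^j\pi)\lesssim K+\|\partial_t^jU\|_k+\|\partial_t^j\pi\|_{k-1}.\tag{4.8}$$

Each commutator term contains both a derivative of $\xi_t$ and a derivative of $\Xi$, each with at most $j-1$ time derivatives. Also, $\mathbb D$ and $A_t$ are linear in $(q,\nabla\eta_t)$, and $\mathbb D$ vanishes in the solid. With (4.4), this gives (4.7).

For (4.8), suppose first that the highest factor is a derivative of $\xi$. Then the $\Xi$ factor is $O(\lambda)$ and (4.5) applies. If instead the highest factor comes from $\Xi$, there are three possibilities.

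* In a commutator it is $\partial\Xi$ with $\partial_t\partial\in\mathcal A$, and its coefficient is $O(\lambda)$. Use (4.5).
* In $\mathbb D\nabla w$ or $1_fA_t:\nabla w$ it is $1_f\partial\nabla w$ with $\partial\in\mathcal A$, and its coefficient is $O(\lambda)$. Use (4.5) again.
* In $\mathcal R_k$ it carries at most $k-1$ spatial derivatives. This gives the last two terms of (4.8).

**Step 2: energy estimates.** Put $M=K^{1/4}(Z+K)^{3/4}$. For $j\le m$ let $z=\partial_t^jw$, and test (4.6) with $z_t$:
$$
\begin{aligned}
&\frac12\frac d{dt}\Big(\int\rho|z_t|^2+\int_{\Omega_s}\mathbb A\nabla z:\nabla z\Big)+\int_{\Omega_f}\mathbb A\nabla z_t:\nabla z_t\\
&\qquad=\frac12\int_{\Omega_s}\mathbb A_t\nabla z:\nabla z-\int G_j:\nabla z_t+\int\partial_t^{j+1}f\cdot z_t+\int\partial_t^j\pi\,\gamma_j .
\end{aligned}\tag{4.9}
$$
Here $\gamma_j=A:\nabla z_t=-[\partial_t^{j+1},A]:\nabla w$. By (2.1), (4.3) and (4.7), the time integrals of the first three terms on the right are $O(KZ)$. For $j<m$ the same holds for the last term, since $\|\gamma_j\|_0\lesssim\lambda Z$ and $\|\partial_t^j\pi\|_0\le Z$.

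For $j=m$ we have no bound on $\partial_t^m\pi$. We put $\varpi=\partial_t^{m-1}\pi$, which satisfies $\|\varpi\|_1\le Z$, and integrate by parts in time. Separating the highest derivatives,
$$
\begin{aligned}
\gamma_m&=H_1:\nabla\partial_t^mw+H_2:\nabla\partial_t^m\eta_t+r_1,\\
\partial_t\gamma_m&=H_1:\nabla\partial_t^{m+1}w+H_2:\nabla\partial_t^{m+1}\eta_t+r_2 .
\end{aligned}
$$
The coefficients $H_1=-(m+1)A_t$ and $H_2=-1_{\Omega_*}D^2\!\det(\nabla\eta)\nabla w$ are $O(\lambda)$ in $W^{1,\infty}$ in each phase. By (4.5) and (4.4), $\|r_1\|_0\lesssim K$ and $\|r_2\|_0\lesssim\lambda Z$. Applying (2.1) with $G=\varpi H_i$ gives
$$\int_0^t\Big|\int\varpi\,\partial_t\gamma_m\Big|\lesssim\int_0^t\lambda Z\big(Z+\|\partial_t^{m+1}w\|_*+\|\partial_t^{m+1}\eta_t\|_*\big)\lesssim KZ .$$
For the endpoint terms, interpolate between $L^2(\Omega_f)$ and $H^2(\Omega_f)$ and use (4.5):
$$\lambda\big(\|\partial_t^mw\|_*+\|\partial_t^m\eta_t\|_*\big)\lesssim K+(KZ)^{1/2}.$$
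So (2.1) gives $|\int\varpi\gamma_m|\lesssim M^2$. Thus the time integral of the right side of (4.9) is $O(M^2)$ for every $j\le m$.

We still need a lower bound for $a=\int_{\Omega_s}\mathbb A\nabla z:\nabla z$. Since $D^2W\ge0$ on $SO(3)$, (4.1) gives $\mathbb A\ge-C\lambda$ in $\Omega_s$. If $a<0$, then (2.2) gives $\|z\|_{1,s}\lesssim\|z\|_0$, and hence
$$a\ge-C\lambda\|z\|_0^2\ge-CKZ .$$
In all cases, therefore,
$$\|z_t\|_0^2+|a|+\int_0^t\|z_t\|_{1,f}^2\lesssim M^2 .$$
One integration in time and (2.2) now give
$$\|\partial_t^{j+1}w\|_0+\|\partial_t^jw\|_1+\Big(\int_0^t\|\partial_t^{j+1}w\|_*^2\Big)^{1/2}\lesssim\langle t\rangle M\qquad(j\le m).\tag{4.10}$$

**Step 3: spatial derivatives.** For $j<m$ let
$$S_j=\sup_{[0,t]}\big(\|\partial_t^jU\|_{m+1-j}+\|\partial_t^j\pi\|_{m-j}\big).$$
Apply Lemma 3 to (4.6) with $k=m-j$, and use (4.8). Interpolation and (2.3) reduce the terms $\|\partial_t^jU\|_k+\|\partial_t^j\pi\|_{k-1}$ to a small multiple of $S_j$, the source terms, and $\|\partial_t^jU\|_0$. With (4.10) we obtain
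$$S_j\lesssim\langle t\rangle M+\sup_{[0,t]}\|\partial_t^{j+2}w\|_{m-j-1}.$$
The last term is bounded by (4.10) if $j\ge m-2$, and by $S_{j+1}+S_{j+2}$ otherwise. Downward induction gives $S_j\lesssim\langle t\rangle M$ for all $j<m$. No power of $t$ is lost in this induction.

The only part of $X$ not yet estimated is $\|w\|_{m+1,f}$, which is at most $K_0+tS_0$. By Young's inequality,
$$X\le C\langle t\rangle^2M\le\tfrac14(Z+K)+C\langle t\rangle^8K .$$
This gives (4.2). ∎

For a solution of (1.1), define
$$L_m(t)=|\eta_t|_{\ell_m}+|q|_{\ell_m+1}+\|\operatorname{dist}(\nabla\eta,SO(3))\|_{L^\infty(\Omega_s)} .$$

**Corollary 5.** *Let $m\ge16$. If an admissible solution satisfies $L_m\le\Lambda\langle t\rangle^{-10}$ and $\|\eta_0-\mathrm{id}\|_{\ell_m}\le\Lambda$, then*
$$|\eta-\mathrm{id}|_{m+1}+|q|_m\le C(m,\Lambda)K_0\langle t\rangle^9 .$$

*Proof.* Take $(w,\pi)=(\eta_t,q_t)$, so that $X=Y\lesssim\langle t\rangle^8K$. The function $y=\int_0^t\langle s\rangle^{-18}Z^2$ then satisfies $y'\lesssim\langle t\rangle^{-2}(K_0^2+y)$. Hence $K\lesssim K_0$ and $Y\lesssim K_0\langle t\rangle^8$. One more integration in time gives the claim. ∎

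## 5. Local existence and uniqueness

**Lemma 6.** *For compatible data with $\nabla\eta_0$ close to $I$, the derivatives $\eta_j=\partial_t^j\eta^a(0)$ and $q_j=\partial_t^jq^a(0)$ are determined by the data. Any fixed finite set of Sobolev norms of $\eta_{j+1}$ and $q_j$ is $O(\varepsilon)$, if $s_0$ is large and $\varepsilon$ is small.*

*Proof.* Suppose that $\eta_0,\dots,\eta_{j+1}$ and $q_0,\dots,q_{j-1}$ are known. The differentiated equations prescribe $\rho\eta_{j+2}+A\nabla q_j$ in each phase, $A:\nabla\eta_{j+2}$ in $\Omega_*$, and the jump of $q_j$ across $\Gamma$. The prescribed values are smooth functions of finitely many derivatives of the known quantities and of $f$, and they vanish for zero data.

These values determine $\operatorname{div}(\rho^{-1}A^TA\nabla q_j)$ in each constrained phase. Since $\eta_{j+2}\in H_0^1$, they also determine the conormal derivative of $q_j$ on $\partial\Omega$ and, in case (I), its jump across $\Gamma$. Thus $q_j$ solves a scalar elliptic transmission problem in case (I), and a problem with Dirichlet data on $\Gamma$ in case (C). Each has at most one solution in $Q$ and obeys the standard Sobolev estimates. Then $\eta_{j+2}$ is determined, and we conclude by induction. ∎

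Call a function of $t$ *flat* if all its derivatives, including the zeroth, vanish at $t=0$.

**Lemma 7.** *Let $(\eta,q)$ be admissible on $[0,T]$. Let $h\in C^\infty([0,T];H^{-1})$ and $g\in C^\infty([0,T];L^2(\Omega_*))$ be flat, with $\int g=0$ in case (I). Then*
$$\mathcal L(w,\pi)=h,\qquad A:\nabla w=g$$
*has a unique flat solution in $C^\infty([0,T];H_0^1\times Q)$. On each interval $[0,t]$, uniformly in $t\le T$,*
$$\|w\|_{C^jH^1}+\|\pi\|_{C^jL^2}\le C_j\big(\|h\|_{C^{j+5}H^{-1}}+\|g\|_{C^{j+5}L^2}\big).\tag{5.1}$$
*If $h=h_0+\operatorname{div}G$ with $h_0$, $G$ and $g$ smooth, then $(w,\pi)$ is smooth.*

*Proof.* **A fixed constraint.** Extend $(A-I)|_{\Omega_f}$ to $\Omega$ by a linear operator bounded on $H^3$, and call the result $\tilde A-I$. Put $Sw=\tilde A^Tw$ in case (C). In case (I) put
$$Sw=\tilde A^Tw+1_s\mathcal B_{\Omega_s}\operatorname{div}\big((A-\tilde A)^Tw\big),$$
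which is well defined because $(A-\tilde A)n=0$ on $\Gamma$. In both cases $\operatorname{div}Sw=A:\nabla w$ in $\Omega_*$.

On $H^1_0(\Omega)$, the operator $S$ is smooth in $t$ and within $O(\delta)$ of the identity for each of the norms $\|\cdot\|_0$, $\|\cdot\|_*$ and $\|\cdot\|_1$. The same therefore holds for $P=S^{-1}$. Subtracting $P$ applied to a Bogovskii lift of $g$, we reduce to $g=0$. In case (C), $g$ is first extended by a constant so that it has mean zero.

**Existence.** Write $w=Pu$, with $u$ in the fixed space $\mathcal V=\{u\in H_0^1:\operatorname{div}u=0\text{ in }\Omega_*\}$. Testing with $P\phi$, for $\phi\in\mathcal V$, gives
$$\mathfrak m(u_{tt},\phi)+\mathfrak b(u_t,\phi)+\mathfrak c(u,\phi)+\mathfrak r(u,\phi)=\langle h,P\phi\rangle .$$
These forms are smooth in $t$, and by (2.2) they have the following properties.

* $\mathfrak m(u,\phi)=\int\rho Pu\cdot P\phi$ is symmetric, bounded and coercive for $\|\cdot\|_0$.
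* $\mathfrak c(u,\phi)=\int_{\Omega_s}\mathbb A\nabla Pu:\nabla P\phi$ is symmetric and bounded for $\|\cdot\|_1$, with $\mathfrak c(u,u)\ge c\|u\|_1^2-C\|u\|_*^2$.
* $\mathfrak b$ and $\mathfrak r$ are bounded for $\|\cdot\|_*$, with $\mathfrak b(u,u)\ge c\|u\|_*^2-C\|u\|_0^2$.

Take Galerkin approximations with zero initial data; they are flat. Differentiate $j$ times and test with $\partial_t^{j+1}u$. Integrate by parts in time in the source term and in the terms containing derivatives of $\mathfrak c$. For any $\epsilon>0$ and flat $z$ we have $\|z(t)\|_*^2\le\epsilon\int_0^t\|z_t\|_*^2+C_\epsilon\int_0^t\|z\|_*^2$. Gronwall's inequality and induction on $j$ then give
$$\|\partial_t^{j+1}u\|_0^2+\|\partial_t^ju\|_1^2+\int_0^t\|\partial_t^{j+1}u\|_*^2\lesssim\|h\|_{C^{j+1}H^{-1}}^2 .$$
This yields existence and uniqueness of $u$. As a functional of $\phi\in H^1_0$, the residual vanishes on $\mathcal V$. It therefore equals $\int\pi\operatorname{div}\phi=\int\pi A:\nabla P\phi$ for a unique $\pi\in Q$, and (5.1) follows.

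**Spatial regularity.** Pulling back by the time-$\tau$ flow of a field $V$ changes the coefficients by $O(\tau)$ in $C^jL^\infty$. So the difference quotients of $(w,\pi)$ solve the same system, with flat data bounded in $C^j(H^{-1}\times L^2)$ for every $j$. By (5.1), $(Vw,V\pi)\in C^\infty([0,T];H^1_0\times Q)$. The new source terms are smooth combinations of $\nabla w$, $\nabla w_t$ and $\pi$, or divergences of such, so the argument iterates to every $V^\alpha$.

This gives interior smoothness and all tangential derivatives. Normal derivatives follow from (2.5), as in Lemma 3. In the fluid, (2.5) expresses $(\partial_3^2w_t,\partial_3\pi)$ through $\partial_3^2w$ and known terms, so each step there also uses Gronwall's inequality in $t$. ∎

**Proposition 8.** *Compatible data for which $(\eta^a,q^a)$ is admissible at $t=0$ have a smooth solution on some interval $[0,T]$. Any two smooth solutions with these data agree near $t=0$.*

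*Proof.* Let $\mathcal K$ be the set of smooth pairs $(\eta,q)$ on $[0,T]$, with $T\le1$, that take values in $(\mathrm{id}+H_0^1)\times Q$, have the same Taylor series at $t=0$ as $(\eta^a,q^a)$, and satisfy
$$[\eta_t,q_t]_m(t)\le r_me^{\kappa_mt}\qquad(m\ge16).$$
We take $\kappa_{16}=0$, and each $r_m$ large enough that $(\eta^a,q^a)\in\mathcal K$. The set $\mathcal K$ is convex and compact in the $C^\infty$ topology. Its elements are admissible if $T$ is small in terms of $r_{16}$.

For $(\eta,q)\in\mathcal K$, both $\mathcal L(\eta_t,q_t)-f_t$ and $A:\nabla\eta_t$ are flat. Lemma 7 gives a unique smooth solution of $\mathcal L(w,\pi)=f_t$, $A:\nabla w=0$ such that $(w-\eta_t,\pi-q_t)$ is flat. Define
$$\Phi(\eta,q)=\Big(\eta_0+\int_0^tw,\ q_0+\int_0^t\pi\Big).$$
We show that $\Phi(\mathcal K)\subset\mathcal K$ using Proposition 4, in which $K_0$ depends only on $m$ and the data.

Let $m=16$, and take $T$ small in terms of $r_{16}$. As long as $X\le2r_{16}$, integration in time shows that (4.1) holds with $\Lambda$ depending only on the data. Then
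$$X\le\tfrac13r_{16}+C(K_0+3T^{1/2}r_{16}).$$
Choose $r_{16}\ge3CK_0$ and then $T$ small. A continuity argument gives $X\le r_{16}$. This fixes $T$.

Let $m>16$. Since $\ell_m\le m-2$, the bounds at level $m-1$ give (4.1), with $\Lambda$ independent of $r_m$ and $\kappa_m$. For $\bar X=\sup e^{-\kappa_mt}X$, (4.2) yields
$$\bar X\le\tfrac13r_m+CK_0+C\kappa_m^{-1/2}(\bar X+r_m).$$
If $r_m\ge6CK_0$ and $C\kappa_m^{-1/2}\le\frac14$, then $\bar X\le r_m$.

By linear uniqueness, $\Phi$ has closed graph, so it is continuous on the compact set $\mathcal K$. The Schauder–Tychonoff theorem gives a fixed point. It satisfies the time derivative of (1.1), and it satisfies (1.1) at $t=0$. Hence it is a solution.

For uniqueness, let $z$ be the difference of two solutions, including the pressures. It is flat by Lemma 6, and we extend it by zero to $t<0$. It solves the linearized system with quadratic source terms. Apply (5.1) and interpolate in each phase of $(t-1,t)\times\Omega$:
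$$\|z\|_{L^2}\lesssim\|z\|_{C^7}^2\lesssim\|z\|_{H^{10}}^2\lesssim\|z\|_{L^2}\|z\|_{H^{20}} .$$
The last factor tends to zero as $t\to0$. Thus $z=0$ for small $t$. ∎

## 6. Observability of the solid

In this section we assume the hypotheses of Theorem 1 on the body, and volume norms are taken on $\Omega_s$. The dissipation does not control the full traction, so we observe only part of it.

* In case (I), $\mathcal Oz$ is the tangential part of $(\mathbb C_0\nabla z)n$.
* In case (C), $\mathcal Oz$ is $(\mathbb C_0\nabla z)n$ minus its $L^2(\Gamma)$-projection onto the constant multiples of $n$.

**Lemma 9.** *Let $\omega\in\mathbb R$, and let $z,\varpi$ be smooth and complex valued, with*
$$-\rho\omega^2z-\operatorname{div}(\mathbb C_0\nabla z)+\nabla\varpi=h,\qquad z|_\Gamma=0 .$$
*Suppose that $\operatorname{div}z=0$ in case (I), and that $\varpi=0$ in case (C). Then, uniformly in $\omega$,*
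$$\|z\|_1+|\omega|\|z\|_0\lesssim\|h\|_0+(1+|\omega|)\|\mathcal Oz\|_{L^2(\Gamma)} .$$

*Proof.* We may take $z$ real. For small $|\omega|$ the estimate follows by testing with $z$, so assume $|\omega|\ge\omega_0>0$.

On $\Gamma$ we have $\nabla z=\partial_nz\otimes n$. In case (I) it follows that $\partial_nz\cdot n=0$. The multiplier $(x\cdot\nabla)z+z$ is then divergence free and tangent to $\Gamma$, so it is orthogonal to $\nabla\varpi$. In both cases, testing with it gives
$$\frac12\int\big(\rho\omega^2|z|^2+\mathbb C_0\nabla z:\nabla z\big)=\int h\cdot\big((x\cdot\nabla)z+z\big)+\frac12\int_\Gamma(x\cdot n)\,\mathbb C_0\nabla z:\nabla z .$$
Therefore
$$\|z\|_1+|\omega|\|z\|_0\lesssim\|h\|_0+\|\partial_nz\|_{L^2(\Gamma)} .$$
On $\Gamma$ we also have $|\partial_nz|^2\lesssim(\mathbb C_0\nabla z)n\cdot\partial_nz$. In case (I), $\partial_nz$ is tangential, so $|\partial_nz|\lesssim|\mathcal Oz|$ and we are done.

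In case (C), write $(\mathbb C_0\nabla z)n=\sigma n+\mathcal Oz$. It remains to bound the constant $\sigma$. Let $\lambda_0,\mu_0$ be the Lamé constants and $k=|\omega|\sqrt{\rho/(\lambda_0+2\mu_0)}$. For $\theta\in\mathbb S^2$, the wave $\theta e^{-ik\theta\cdot x}$ solves the homogeneous equation. Green's identity and the divergence theorem give
$$k\,|\sigma|\,|\widehat{1_s}(k\theta)|\le|\hat h(k\theta)|+C\|\mathcal Oz\|_{L^2(\Gamma)},\tag{6.1}$$
where $h$ is extended by zero. Since $h$ has bounded support, integration along rays from $k\theta$ to infinity gives
$$k^2\int_{\mathbb S^2}|\hat h(k\theta)|^2d\theta\le2\int_{\mathbb R^3}|\hat h||\nabla\hat h|\lesssim\|h\|_0^2 .$$
Take $L^2(\mathbb S^2)$ norms in (6.1) and use (P). The result is $|\sigma|\lesssim\|h\|_0+k\|\mathcal Oz\|_{L^2(\Gamma)}$. ∎

**Lemma 10.** *There is $T_0\ge1$ with the following property. Let $J$ be an interval of length $T_0$, and let smooth functions $u$, $p$ and $\sigma(t)$ satisfy*
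$$\rho u_{tt}-\operatorname{div}(\mathbb C_0\nabla u-pI)=f_1\quad\text{in }J\times\Omega_s,$$
$$(\mathbb C_0\nabla u-pI)n=\sigma(t)n+f_2,\qquad u_t=f_3\quad\text{on }J\times\Gamma .$$
*In case (I), suppose that $\operatorname{div}u=f_4$. In case (C), suppose that $p=0$ and $\int_{\Omega_s}\operatorname{div}u=f_4$. Then*
$$\sup_J\big(\|u_t\|_0+\|\operatorname{sym}\nabla u\|_0\big)\lesssim\kappa:=\sum_i\|f_i\|_{C^7}.$$

*Proof.* Subtract from $u_t$ an extension of $f_3$. In case (I) use the stationary Stokes extension with divergence $\partial_tf_4$; in case (C) use the harmonic extension. The extension is $O(\kappa)$ in $C^2(J;H^2)$.

The difference $w$ vanishes on $\Gamma$ and is divergence free in case (I). It solves the same equation, with pressure $p_t$ and a source of size $O(\kappa)$ in $L^2$. Moreover, $\mathcal Ow=O(\kappa)$ in $C^1(J;L^2(\Gamma))$. The energy
$$E=\int\big(\rho|w_t|^2+\mathbb C_0\nabla w:\nabla w\big)$$
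satisfies $|E'|\lesssim\kappa E^{1/2}$. Hence $\sup_JE\le2\inf_JE+C(T_0)\kappa^2$.

Choose $\chi\in C_c^\infty(J)$ equal to $1$ on the middle third of $J$, with $|\chi'|+|\chi''|\lesssim T_0^{-1}$. Apply Lemma 9 to the Fourier transform in time of $\chi w$. Plancherel's theorem gives
$$T_0\inf_JE\le CT_0^{-1}\sup_JE+C(T_0)\kappa^2,$$
with $C$ independent of $T_0$. We now fix $T_0$ large. Then $\sup_JE\lesssim\kappa^2$, so $\|u_t\|_1+\|u_{tt}\|_0\lesssim\kappa$.

At each time we therefore have
$$\int\mathbb C_0\nabla u:\nabla\phi-\int(p+\sigma)\operatorname{div}\phi=O(\kappa)\|\phi\|_1\qquad(\phi\in H^1(\Omega_s)).$$
The divergence maps $H^1(\Omega_s)$ onto $L^2(\Omega_s)$, and $\mathbb C_0$ annihilates skew matrices by frame indifference. Thus $\|p+\sigma\|_0\lesssim\|\operatorname{sym}\nabla u\|_0+\kappa$.

By Korn's inequality, we can subtract an infinitesimal rigid motion from $u$ to obtain $\phi$ with $\|\phi\|_1\lesssim\|\operatorname{sym}\nabla u\|_0$. For this $\phi$, the pressure term is $O(\kappa)\|p+\sigma\|_0$ in both cases. It follows that $\|\operatorname{sym}\nabla u\|_0\lesssim\kappa$. ∎

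## 7. Proof of Theorem 1

Fix $N=2000$. By Lemma 6, choose $s_0$ so that $K_0\lesssim\varepsilon$ at level $N$. Proposition 8 gives a local solution. Suppose that on $[0,T]$,
$$L_N(t)\le\tfrac14\delta\langle t\rangle^{-10}.\tag{7.1}$$
For small $\varepsilon$ this holds strictly at $t=0$, and it implies admissibility. Corollary 5 gives
$$|\eta-\mathrm{id}|_{N+1}+|q|_N\lesssim\varepsilon\langle t\rangle^9.\tag{7.2}$$
In Steps 1–4, implicit constants do not depend on $T$ or $\varepsilon$.

The physical energy
$$\mathcal E=\frac12\int_\Omega\rho|\eta_t|^2+\int_{\Omega_s}W(\nabla\eta)$$
satisfies, for $t\ge1$,
$$-\mathcal E'=\int_{\Omega_f}\mathbb B(\nabla\eta)\nabla\eta_t:\nabla\eta_t\gtrsim\|\eta_t\|_{1,f}^2.\tag{7.3}$$
Also $W\simeq\operatorname{dist}^2(\cdot,SO(3))$ near $SO(3)$.

**Step 1: interpolation on a time window.** Let $J=[t_0,t_0+T_0]\subset[1,T]$, and put
$$e^2=\mathcal E(t_0),\qquad D^2=\mathcal E(t_0)-\mathcal E(t_0+T_0).$$
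For $m\ge N$, let $\Theta>0$ be any bound for $|\eta-\mathrm{id}|_{m+1}+|q|_m$ on $J$. Then $e\lesssim\Theta$.

By geometric rigidity there are $R\in SO(3)$ and $b\in\mathbb R^3$ with $\|\eta(t_0)-Rx-b\|_{1,s}\lesssim e$. Define
$$u=R^T(\eta-b)-x\quad\text{on }J\times\Omega_s .$$
Write $\|\cdot\|_{(k)}$ for the space-time $H^k$ norm over $J$, taken in each phase. Then
$$\|u\|_{(0)}+\|\eta_t\|_{(0)}\lesssim e,\qquad\|(u,\eta_t,q)\|_{(m)}\lesssim\Theta .$$
By (1.1), (2.3) and the bound $|DW|\lesssim W^{1/2}$,
$$\|q\|_{(0)}\lesssim\|\eta_t\|_{(1)}+e\lesssim\Theta(e/\Theta)^{1-1/m}.$$
Interpolation now gives
$$\|(u,\eta_t,q)\|_{(k)}\lesssim\Theta\,(e/\Theta)^{1-(k+1)/m}\qquad(k<m).\tag{7.4}$$
Since $\operatorname{dist}(\nabla\eta,SO(3))\le|\nabla u|$, Sobolev embedding yields
$$\sup_JL_{m+1}\lesssim e^{2/5}\Theta^{3/5},\qquad\|(u,q)\|_{C^{10}}\lesssim e^{3/4}\Theta^{1/4}.\tag{7.5}$$
For $m=N$, (7.1) and (7.2) allow us to take $e\Theta\lesssim\varepsilon$. Hence
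$$\|(u,q)\|_{C^{10}}^2\lesssim\varepsilon^{1/2}e.\tag{7.6}$$
So quadratic terms are small relative to $e$, even if they lose derivatives.

**Step 2: the dissipation controls the energy.** By frame indifference, in the solid
$$\rho u_{tt}=\operatorname{div}\big(DW(I+\nabla u)-q\operatorname{cof}(I+\nabla u)\big).$$
The traction of this stress on $\Gamma$ equals
$$R^T\big(\mathbb B(\nabla\eta)\nabla\eta_t\big)^fn-q^f\operatorname{cof}(I+\nabla u)n .$$
Let $\bar q(t)$ be the mean of $q$ over $\Omega_f$. The fluid momentum equation and (7.1) give
$$\|q-\bar q\|_{C^7(J\times\Omega_f)}\lesssim\|\eta_t\|_{C^{10}(J\times\Omega_f)} .$$
In case (I), $\det(I+\nabla u)=1$, so $\operatorname{div}u$ is at least quadratic in $\nabla u$. In case (C), $\int_{\Omega_s}\det(I+\nabla u)=|\Omega_s|$, so the same is true of $\int_{\Omega_s}\operatorname{div}u$.

Thus Lemma 10 applies with $p=q|_{\Omega_s}$ and $\sigma=-\bar q$. By (7.6),
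$$\kappa\lesssim\|\eta_t\|_{C^{10}(J\times\Omega_f)}+\varepsilon^{1/2}e .$$
Since $W(I+\nabla u)\lesssim|\operatorname{sym}\nabla u|^2+|\nabla u|^4$, the lemma shows that $e$ obeys the same bound. For small $\varepsilon$ we absorb $\varepsilon^{1/2}e$. Then (7.3) and interpolation give, for every $m\ge N$,
$$e\lesssim\|\eta_t\|_{C^{10}(J\times\Omega_f)}\lesssim D^{1-13/m}\Theta^{13/m}.$$
Equivalently,
$$D^2\ge c_m\,e^2(e/\Theta)^{\beta},\qquad\beta=\frac{26}{m-13}.\tag{7.7}$$

**Step 3: decay.** Suppose that $|\eta-\mathrm{id}|_{m+1}+|q|_m\le h\langle t\rangle^9$ on $[0,T]$. We claim that
$$\mathcal E(t)^{1/2}\le C_{m,p}\,h\langle t\rangle^{-p}\qquad\text{whenever }p>0\text{ and }\beta(p+9)<1.\tag{7.8}$$
Put $e_i=\mathcal E(1+(i-1)T_0)^{1/2}$ for $i\geq1$. This sequence is nonincreasing, $e_1\lesssim h$, and (7.7) gives
$$e_{i+1}^2\le e_i^2\Big(1-c\big(e_i/(hi^9)\big)^\beta\Big).$$
If $e_i\ge hi^{-p}$ and $i$ exceeds a fixed threshold, the last factor is at most
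$$1-ci^{-\beta(p+9)}\le\big(i/(i+1)\big)^{2p}.$$
In that case $(i+1)^pe_{i+1}\le i^pe_i$. If instead $e_i<hi^{-p}$, then $(i+1)^pe_{i+1}\le2^ph$. Hence $i^pe_i\lesssim h$, which proves (7.8).

**Step 4: global existence.** For $m=N$ we have $49\beta=1274/1987<1$. So (7.2) and (7.8) give $\mathcal E^{1/2}\lesssim\varepsilon\langle t\rangle^{-40}$. Apply (7.5) on $[t-T_0,t]$ when $t\ge1+T_0$, and use (7.2) for earlier times. We get
$$L_N(t)\lesssim\varepsilon\langle t\rangle^{-16+27/5}\le\varepsilon\langle t\rangle^{-10}.\tag{7.9}$$
For small $\varepsilon_0$ this strictly improves (7.1). Hence (7.9) holds on the whole maximal interval of existence $[0,T^*)$. Integrating it gives the uniform bound in the theorem.

Suppose that $T^*<\infty$. Starting from (7.2), Corollary 5 and induction on $m$ bound every derivative of $(\eta,q)$ on $[0,T^*)$. So the solution extends smoothly to $T^*$, where it is admissible. By Borel's lemma its values at $T^*$ are compatible data. Proposition 8 continues the solution with the same Taylor series, a contradiction. Thus $T^*=\infty$. Uniqueness follows by applying Proposition 8 at the last time up to which two solutions agree.

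**Step 5: decay of all norms.** Constants may now depend on the solution. Suppose that
$$|\eta-\mathrm{id}|_{m+1}+|q|_m\lesssim\langle t\rangle^9\tag{7.10}$$
for some $m\ge N$. Since $\mathcal E^{1/2}\lesssim\langle t\rangle^{-40}$, (7.5) gives $L_{m+1}\lesssim\langle t\rangle^{-10}$. Corollary 5 needs no smallness of $\Lambda$, so (7.10) holds for $m+1$. By induction it holds for all $m$.

Since $\beta\to0$ as $m\to\infty$, (7.8) shows that $\mathcal E$ decays faster than any power. By (7.4), so does every derivative of $\eta_t$ and $q$. Therefore
$$\eta_\infty=\eta_0+\int_0^\infty\eta_t\,dt$$
is smooth, and the convergence has the stated rate. Finally, $\mathcal E\to0$ gives $\nabla\eta_\infty\in SO(3)$ in $\Omega_s$. By geometric rigidity, $\eta_\infty$ is a rigid motion there. ∎

## 8. The shape condition

*Proof of Proposition 2.* The integral in (P) is continuous in $k$. It is positive because $\Omega_s$ is not a Schiffer domain. So it suffices to consider large $k$. We have
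$$\widehat{1_s}(k\theta)=\frac ik\int_\Gamma(n\cdot\theta)e^{-ik\theta\cdot x}\,dS .$$
Suppose that $\pm\theta_0$ are regular values of the Gauss map. For $\theta$ near $\theta_0$, there are finitely many points $x_j(\theta)$ at which $n=\pm\theta$, and they depend smoothly on $\theta$. Stationary phase gives, uniformly near $\theta_0$,
$$k^2\,\widehat{1_s}(k\theta)=\sum_ja_j(\theta)e^{-ikh_j(\theta)}+O(k^{-1}),\qquad h_j=\theta\cdot x_j .\tag{8.1}$$
Here $a_j$ is smooth and $|a_j|=2\pi|\mathsf K(x_j)|^{-1/2}$, where $\mathsf K$ is the Gauss curvature. The spherical gradient of $h_j$ is the projection of $x_j$ onto $\theta^\perp$.

(a) The hypothesis is open in the chosen point, because a normal line cannot meet $\Gamma$ again within a fixed distance of its foot. By Sard's theorem, we may therefore assume that the point is $x_1(\theta_0)$, with $\theta_0$ as above. Then $\nabla(h_1-h_j)\ne0$ near $\theta_0$ for every $j\ne1$.

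Integrate (8.1) against $\varphi\,\overline{a_1}e^{ikh_1}$, where $\varphi\ge0$ is a cutoff near $\theta_0$. By non-stationary phase the result tends to $\int\varphi|a_1|^2>0$. The Cauchy–Schwarz inequality gives (P).

(b) Now (8.1) holds for all $\theta$ and has two terms. If $|a_1|\ne|a_2|$ somewhere, (P) follows from the triangle inequality. Otherwise the Gauss curvature is an even function of the normal. By uniqueness in the Minkowski problem, $\Omega_s$ is then centrally symmetric. If (a) also fails, then $\nabla(h_1-h_2)=0$ everywhere, so the width is constant. A centrally symmetric body of constant width is a ball, which is excluded.

It remains to prove the last assertions. Condition (a) is open under $C^\infty$ perturbations of $\Gamma$. It is also dense: choose $\theta_0$ as above, and move a small patch around $x_1$ slightly, perpendicular to $\theta_0$, so that $x_1$ lies on none of the lines $x_j+\mathbb R\theta_0$ with $j\neq1$.

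For each integer $l$, consider the shapes for which $\widehat{1_s}$ vanishes on no sphere $\{|\xi|=k\}$ with $k\le l$. This set is open. It is dense because it contains every shape with non-analytic boundary [20]. Hence (P) holds on a residual set.

For an ellipsoid, $|\widehat{1_s}(\xi)|=|b(|M\xi|)|$ for an invertible matrix $M$ and a function $b$ with isolated zeros. Unless the ellipsoid is a ball, $|M\xi|$ is not constant on any sphere about the origin. So it is not a Schiffer domain, and (b) applies. ∎

**The compressible ball.** Let $\Omega_s$ be a ball and $W$ isotropic in case (C). Take $\eta_0=\mathrm{id}$, $f=0$, and a small nonzero radial field $v_0\in C_c^\infty(\Omega_s)$. The local solution of elastodynamics with clamped boundary [7] is radial, so its traction on $\Gamma$ has the form $\sigma(t)n$. Together with a fluid at rest at pressure $-\sigma(t)$, it solves (1.1).

If a global solution as in Theorem 1 existed, uniqueness and continuation would force it to have this form at all times. Its energy would be a positive constant, contradicting decay. So a restriction on the shape is unavoidable in case (C), whereas Theorem 1 shows that none is needed in case (I).
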